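# LIOUVILLE ACTION AT THE BOUNDARY OF MODULI SPACE

Claude

*Autonomous unpublished manuscript*

## Factorization, Compactification And Intersection Numbers

**ABSTRACT**

The classical Liouville action is a potential for the first tautological class on the moduli space of smooth curves. We carry this relation to the boundary, for arbitrary positive cone angles. First we show that, once an explicit divergent term is removed, the action factorizes into the actions of hyperbolic and flat components, with no restriction on the relative rates of degeneration. Next we construct a compactification by stable cone surfaces which extends Hassett's beyond the angle $2\pi$, as asked for by Sauvaget and by Chen and Mullane. In positive genus we prove that no algebraic compactification can play this role once one angle exceeds $2\pi$. Finally we show, in every genus, that the leading coefficient of the Weil–Petersson volume at zero area is Veech's volume of flat surfaces. This expresses the latter through intersection numbers for all real angles that are not multiples of $2\pi$.

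## 1 Introduction

Zograf and Takhtajan [1] proved that the classical Liouville action is a potential for the Weil–Petersson form on Schottky space. Combining this with Wolpert's description of the first tautological class [2], Matone [3] obtained

$$\kappa_1=\frac{i}{2\pi^2}\,\overline\partial\partial S_{cl},\tag{1.1}$$

which places the action inside the correlators of topological gravity. Eq.(1.1) concerns smooth closed surfaces, whereas the correlators live on a compactification. One therefore needs to know what becomes of the action at the boundary.

The question is delicate in the presence of cone points of angles $2\pi a_i$. For $a_i<1$ the Weil–Petersson form is Kähler [4], the natural compactification is Hassett's [5], and the volumes are intersection numbers on it [6]. Beyond a full turn the form is in general indefinite. Sauvaget [7] proposed a definition of the volumes in this range, and Tan, Wang and Zhang [8] recently proved his comparison conjecture. They express the classes of all powers of the form as sums over stable graphs. Their tool is a quadratic minimization on the dual graph, which also controls the holonomy around pinching circles. This is the work closest to ours, and we claim no novelty for the minimization (3.1) below.

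To our knowledge three points remain open.

- The first is the finite part of the action at the boundary.
- The second is the construction of a compactification for angles above $2\pi$, posed in [7] and in [9, Problem 2.4(2)].
- The third is the zero-area limit. In [8, Theorem 1.4] the decay of the volume is sharp in genus zero and one, while in higher genus upper bounds are given. The volumes of moduli spaces of flat surfaces, introduced by Veech [10], were proved finite by Sauvaget and computed by him for almost all angles [11].

We treat these points in turn. Section 2 fixes the action and derives the conical form of (1.1). This part is background.

In section 3 we prove our main result. For plumbing parameters $t_e\to0$,

$$S=-\sum_e b_e^2\log|t_e|^{-2}+\sum_vS_v(b)+o(1),\tag{1.2}$$

where $b$ is an explicit flow on the dual graph and $S_v$ is the action of the component $v$. We also determine the limiting metrics. Formulas of this shape are expected from the semiclassical bootstrap [12]. Earlier rigorous results concern cusps [2,13], merging cone points [14] and height pairings [15], which correspond to the flat case.

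In section 4 we deduce the compactification and the obstruction to an algebraic one. The obstruction has the same origin as the one found for Jacobi forms in [16].

In section 5 we prove that the volume vanishes to order exactly $2g-3+n$ at zero area, for non-integral $a_i$, with Veech's volume as coefficient. The graph sum of [8] is used only in the last corollary.

## 2 Liouville Action And The First Tautological Class

Here we define the action relative to a reference metric adapted to plumbing. We then derive the analogue of (1.1) and an upper bound for the resulting form. Throughout, $\mathcal M=\mathcal M_{g,n}$, $N=3g-3+n$ and $dd^c=\frac{i}{2\pi}\partial\overline\partial$.

### 2.1 The Action

Let $\Sigma$ be a compact Riemann surface of genus $g$ with $n$ points $x_h$. Choose coordinates $z_h$ centred at them, with disjoint discs $|z_h|<2$. The *ends* are the discs $|z_h|<1$, where we put $\tau=-\log|z_h|$. Their complement is the *core*.

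Fix a metric $e^{\hat\varphi}|dz|^2$ on the punctured surface, equal to $|dz_h/z_h|^2$ for $|z_h|<2$, with area form $d\hat A$. The form $\hat\Theta=dd^c\hat\varphi$ is supported in the core and has mass $2g-2+n$. For real weights $b=(b_h)$ set

$$\chi(b)=2g-2+n-\sum_hb_h,\qquad \hat\Theta_b=\hat\Theta-\sum_hb_h\sigma_h,$$

where $\sigma_h$ is the uniform probability measure on $|z_h|=1$. Let $dA_b$ equal $d\hat A$ on the core and $e^{-2b_h\tau}d\hat A$ on the ends.

We call $b$ *admissible* if $\chi(b)=0$, or if $\chi(b)>0$ and all $b_h\ge0$. For $w\in W^{1,2}(\Sigma)$ put

$$Q_b(w)=\frac1{4\pi}\int|\nabla w|^2-2\int w\,\hat\Theta_b,\qquad I_b(w)=Q_b(w)+\frac1\pi\int e^w dA_b ,\tag{2.1}$$

omitting the last term when $\chi(b)=0$. The *Liouville action* is $S(b)=\min I_b$. Its normalization corresponds to $S_{cl}/\pi$ in (1.1).

If $\chi(b)>0$ there is a unique conformal metric of curvature $-1$ with angles $2\pi b_h$, a zero angle meaning a cusp [17]. Write its area form as $dA=e^\varphi d^2z=e^wdA_b$. Then $w\in W^{1,2}$ is bounded near cone points, equals $-2\log\tau+O(1)$ at cusps, and solves

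$$dd^cw+\hat\Theta_b=\frac1{2\pi}e^wdA_b .\tag{2.2}$$

By strict convexity $w$ is the unique minimizer. The area is $2\pi\chi(b)$.

If $\chi(b)=0$ the minimizer is bounded and unique up to a constant. It defines a flat metric which behaves as $|z_h|^{2b_h-2}|dz_h|^2$ at $x_h$.

Suppose the reference measure $dA_b$ is multiplied by $e^\delta$, so that $\hat\Theta_b'=\hat\Theta_b+dd^c\delta$. Substituting $w'=w-\delta$ gives

$$S'=S+\int\delta\,(\hat\Theta_b+\hat\Theta_b').\tag{2.3}$$

### 2.2 $\kappa(a)=\hat\kappa-dd^cS$

From now on the marked points have fixed weights $a_i>0$. Consider a holomorphic family $\pi$, with $z_i$ holomorphic and $\hat\varphi$ smooth on the total space. By (2.3), rounding the corner of $dA_a$ along $|z_i|=1$ changes $S$ by a constant. We do so in this subsection, and then $\hat\Theta_a$ is a smooth form on the total space.

Choose $q>1$ with $|z|^{2a_i-2}\in L^q_{loc}$ for all $i$. The linearization of (2.2) is invertible from $W^{2,q}$ to $L^q$. Hence, in a trivialization preserving the $z_i$, the solution $w$ is a smooth function of the moduli with values in $W^{2,q}\subset C^0\cap W^{1,2}$. Put

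$$\Theta=dd^c\varphi=\hat\Theta_a+dd^cw,\qquad \kappa(a)=\pi_*\Theta^2,\qquad\hat\kappa=\pi_*\hat\Theta_a^2=\pi_*\hat\Theta^2 .$$

For $n=0$, $\kappa(a)$ is the form $\kappa_1$ of (1.1).

We have $\Theta^2-\hat\Theta_a^2=dd^c[w(\Theta+\hat\Theta_a)]$, and the fibre integral of the bracket is $-Q_a(w)$. Fibre integration commutes with $dd^c$, as one sees by approximating $w$ by smooth functions in $W^{2,q}$. Since the area is constant,

$$\kappa(a)=\hat\kappa-dd^cS .\tag{2.4}$$

### 2.3 Holonomy And An Upper Bound

Represent a tangent vector by a smooth Beltrami differential $\mu$ vanishing near the marked points, and consider the family $t\mu$. The lift of $\partial_t$ given by the underlying trivialization is $X=\partial_t+\xi\partial_z$, with $\xi_{\bar z}=\mu$ at $t=0$ and $[X,\overline X]=0$. Set

$$f=X\varphi+\xi_z,\qquad\beta=\varphi_{t\bar z}+\xi\varphi_{z\bar z},\qquad\gamma=\partial\overline\partial\varphi(X,\overline X).$$

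The Lie derivative of $dA$ along $X$ is $f\,dA$. Since $\overline X\xi=0$, we get $\overline Xf=\gamma-|\mu|^2$. Differentiating the constant area twice gives $\int(\overline Xf+|f|^2)dA=0$. The determinant of $\partial\overline\partial\varphi$ is $\frac12\gamma e^\varphi-|\beta|^2$, so that

$$\kappa(a)=\frac1{2\pi^2}\left[\int(|\mu|^2-|f|^2)\,dA-2\int|\beta|^2d^2z\right]i\,dt\wedge d\bar t .\tag{2.5}$$

In particular

$$\kappa(a)\le\frac{\chi(a)}{\pi}\,\|\mu\|_\infty^2\;i\,dt\wedge d\bar t .\tag{2.6}$$

The infimum of $\|\mu\|_\infty$ over such representatives is the Teichmüller norm.

We now check that $2\pi^2\kappa(a)$ is the Weil–Petersson form defined by holonomy [18,8]. The holonomy is that of the flat connection

$$\mathcal A=\frac12\begin{pmatrix}\rho&\theta\\ \bar\theta&-\rho\end{pmatrix},\qquad\theta=e^{\varphi/2}dz,\qquad\rho=\tfrac12(\partial-\overline\partial)\varphi .$$

Up to diagonal gauge transformations its derivatives along $X$ and $\overline X$ are

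$$\dot{\mathcal A}_X=\frac12\begin{pmatrix}-\beta d\bar z&f\theta+\mu\bar\theta\\0&\beta d\bar z\end{pmatrix},\qquad \dot{\mathcal A}_{\overline X}=\frac12\begin{pmatrix}\bar\beta dz&0\\ \bar f\bar\theta+\bar\mu\theta&-\bar\beta dz\end{pmatrix}.$$

At coordinate distance $r$ from a marked point, interior estimates show that these forms and the radial part of $\mathcal A$ are $O(r^{\epsilon-1})$ for some $\epsilon>0$. Integration along rays writes each variation as $d_{\mathcal A}$ of a section of size $O(r^\epsilon)$. Passing to compactly supported representatives therefore produces no boundary term. Multiplying the matrices, Goldman's form is

$$2\int\mathrm{tr}\,\big(\dot{\mathcal A}_X\wedge\dot{\mathcal A}_{\overline X}\big)=2\pi^2\kappa(a)(\partial_t,\partial_{\bar t}).\tag{2.7}$$

## 3 Factorization Of The Liouville Action

In this section we determine the action near a stable curve up to a vanishing error. The divergent part is removed exactly, by a shift of the Liouville field which is linear on the necks. What is left is a convergent variational problem.

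### 3.1 Flows On The Dual Graph

Let $\Gamma$ be the dual graph of a stable curve. Its normalized components $\Sigma_v$ have genus $g_v$ and $n_v$ special points, and they depend on moduli $s$. Give them coordinates and reference metrics as in section 2.1, with cores $K_v$.

For each edge $e=(h,h')$ impose $z_hz_{h'}=t_e$, with $|t_e|<1/4$. The parameters $(s,t)$ form a chart of $\overline{\mathcal M}$. The cores are joined by flat necks of circumference $2\pi$ and length $\ell_e/2$, where $\ell_e=\log|t_e|^{-2}$. The reference metrics glue, and $\hat\kappa=\sum_v\hat\kappa_v$ depends only on $s$. We write $S(s,t)$ for the action of the plumbed curve and $S_v(s;b)$ for that of $\Sigma_v$.

A *flow* assigns a real number $b_h$ to each half-edge, with $b_{h'}=-b_h$ on edges and $b_i=a_i$ on legs. Put $b_e^2=b_h^2$ and $\chi_v=2g_v-2+n_v-\sum_{h\in v}b_h$, so that $\sum_v\chi_v=\chi(a)$. For $\chi(a)\ge0$ define

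$$E(\ell)=\min\Big\{\sum_e\ell_eb_e^2\ :\ \chi_v\ge0\text{ for all }v\Big\}.\tag{3.1}$$

The constraint set is nonempty because $\Gamma$ is connected. The minimizer $b(\ell)$ is unique. Among flows satisfying the constraints it is characterized by the existence of multipliers $p_v$ with

$$p_v\le0,\qquad p_v\chi_v=0,\qquad p_v-p_{v'}=\ell_eb_h\quad(h\in v,\ h'\in v').\tag{3.2}$$

If $\chi_v>0$ then $p_v=0$, so all $b_h$ at $v$ are nonnegative. Hence $b(\ell)$ is admissible at every vertex.

The flow $b(\ell)$ is bounded independently of $\ell$. Indeed, every edge leaving a set $\{p\ge c\}$ carries a positive outgoing flow, and the total outflow is bounded because $0\le\chi_v\le\chi(a)$.

### 3.2 The Factorization Formula

**Theorem 1.** *Let $a_i>0$ and $\chi(a)\ge0$, and let $s$ range in a compact set.*

*(i) The function $S(s,t)+E(\ell)$ is bounded.*

*(ii) If $\chi(a)>0$, then as $t\to0$, uniformly in $s$,*

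$$S(s,t)=-E(\ell)+\sum_vS_v\big(s;b(\ell)\big)+o(1).\tag{3.3}$$

*(iii) Suppose $\chi(a)>0$, $t^k\to0$, $s^k\to s$ and $b(\ell^k)\to b$. On a component with $\chi_v(b)>0$ the metrics converge to the hyperbolic metric with angles $2\pi b_h$. On a component with $\chi_v(b)=0$ they tend to zero, and after rescaling they converge to the flat metric with weights $b_h$. Convergence is smooth away from the special points, and no area concentrates at those points.*

The proof takes four steps.

**The shift.** Let $p\le0$ be the function equal to $p_v$ on $K_v$ and on its marked ends, and to $p_v-2b_h\tau$ on the necks. It is continuous by (3.2).

In $Q_a(w+p)$ the Dirichlet energy of $p$ contributes $E$. The term $-2\int p\,\hat\Theta_a$ contributes $-2E$, again by (3.2). The cross term on a neck is $2b_h\int w\,\sigma_h+2b_{h'}\int w\,\sigma_{h'}$. Thus we have the exact identity

$$I_a(w+p)+E=\frac1{4\pi}\int|\nabla w|^2-2\sum_v\int w\,\hat\Theta_{v,b}+\frac1\pi\int e^{w+p}dA_a .\tag{3.4}$$

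When $\chi(a)=0$ the exponential terms are absent here and below.

**Uniform bounds.** Take $w=-2\log(1+\tau)$ on each neck, with $\tau$ measured from the nearer core, and $w=0$ elsewhere. Since $p\le0$, the right side of (3.4) is bounded above.

For arbitrary $w$ let $m_v$ be its mean on $K_v$. The Poincaré, trace and Jensen inequalities on the cores give

$$I_a(w+p)+E\ge\frac1{8\pi}\int|\nabla w|^2-C+\sum_v\big(c\,e^{m_v+p_v}-2\chi_vm_v\big),\qquad c>0 .\tag{3.5}$$

As $p_v\chi_v=0$, each bracket is at least $-C\chi_v(1+|\log\chi_v|)$, read as $0$ when $\chi_v=0$. This proves (i). It also shows that the minimizer, written as $w+p$, has $\int|\nabla w|^2\le C$.

**The upper limit.** Take a sequence as in (iii) and write $b^k=b(\ell^k)$. The limit $b$ is admissible at every vertex. Let $w_v$ minimize $I_b$ on $\Sigma_v(s)$, and fix $\epsilon>0$.

On every end which is not a hyperbolic cusp, add $-2\log(1+\tau/R)$ to $w_v$. This function vanishes on the core and has Dirichlet energy $O(1/R)$. For large $R$ it raises $I_b$ by less than $\epsilon$. The new function $\tilde w_v$ equals $-2\log(1+\tau)+O(1)$ on every end, so $\int e^{\tilde w_v}d\hat A<\infty$. If $\chi_v(b)=0$, subtract a constant to make this integral less than $\epsilon$. This does not change $Q_b$.

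On the plumbed curve define $w$ to be $\tilde w_v$ on $K_v$, on its marked ends and on the adjacent thirds of the necks. On the middle third of a neck interpolate linearly between the two functions. There both equal $-2\log\ell_e+O(1)$, and their Dirichlet integrals tend to zero. Hence the middle thirds contribute $o(1)$ to (3.4).

If $\chi_v(b)>0$, then $p_v^k=0$ and $b^k_h\ge0$ for large $k$. The area term near $v$ then tends to $\frac1\pi\int e^{\tilde w_v}dA_b$ by dominated convergence. If $\chi_v(b)=0$ it is at most $\epsilon+o(1)$, because $p\le0$. Letting $\epsilon\to0$,

$$\limsup_k\,(S+E)\le\sum_vS_v(s;b).\tag{3.6}$$

**The lower limit.** Let $w^k+p^k$ be the minimizers. Their shifted Dirichlet integrals are bounded. If $\chi_v(b)>0$, the means $m_v^k$ are bounded by (3.5), and along a subsequence $w^k$ converges weakly in $W^{1,2}_{loc}$ and almost everywhere on the punctured component. If $\chi_v(b)=0$, the same holds for $w^k-m^k_v$. The limits $w_v^\infty$ have finite Dirichlet integral, so they lie in $W^{1,2}(\Sigma_v)$.

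In (3.4) the Dirichlet term is lower semicontinuous and the linear terms are weakly continuous. At vertices with $\chi_v(b)>0$ we apply Fatou's lemma to the area. At the others the mean $m^k_v$ and the area contribute at least the bracket in (3.5), whose lower limit is nonnegative since $\chi_v^k\to0$. Thus

$$\liminf_k\,(S+E)\ge\sum_vI_b(w_v^\infty)\ge\sum_vS_v(s;b).\tag{3.7}$$

By (3.6) equality holds throughout, and each $w_v^\infty$ is the minimizer on its component.

The last two steps also apply to a single component with its ends left unplumbed. They show that $S_v(s;b)$ is continuous in $s$ and in the admissible weights $b$. Since $b(\ell)$ is bounded, every sequence with $t\to0$ has a subsequence of the kind just treated, and (ii) follows.

The limiting hyperbolic components have total area $2\pi\sum_v\chi_v(b)=2\pi\chi(a)$, which is all the area there is. By Fatou's lemma none remains at the special points or on the other components. On those components Jensen's inequality then gives $m_v^k+p^k_v\to-\infty$. Finally, Trudinger's inequality bounds the exponentials in every $L^q_{loc}$. Elliptic regularity for (2.2) gives smooth convergence, which proves (iii). $\square$

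### 3.3 The Boundary Form Of Eq.(1.1)

Neither $E$ nor $b(\ell)$ depends on $s$. Hence (2.4) and (3.3) give, as currents in $s$,

$$\kappa(a)\big|_{t=t^k}\longrightarrow\sum_v\big(\hat\kappa_v-dd^cS_v(s;b)\big)\qquad\text{if }t^k\to0,\ b(\ell^k)\to b .\tag{3.8}$$

The relation between the action and the first tautological class thus passes to each component, with new angles at the nodes.

As an example let $g\ge1$, $\chi(a)>0$ and $a_n>1$. Take a sphere carrying only $x_n$, joined at two nodes to a curve of genus $g-1$. The latter is stable because $2g-2+n>a_n>1$. The flows $b_1,b_2$ into the sphere must satisfy $b_1+b_2\ge a_n-1$, and we find

$$b_1=(a_n-1)\frac{\ell_2}{\ell_1+\ell_2},\qquad b_2=(a_n-1)\frac{\ell_1}{\ell_1+\ell_2},\qquad E=(a_n-1)^2\frac{\ell_1\ell_2}{\ell_1+\ell_2}.\tag{3.9}$$

The cone point splits in two, and the division of its angle depends on the ratio $\ell_1/\ell_2$.

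## 4 Compactified Moduli Space

Here we organize the limits found in Theorem 1 into a compact space. We then show that for large angles no algebraic compactification can replace it. In this section $\chi(a)>0$.

### 4.1 Stable Cone Surfaces

An *$a$-stable cone surface* consists of the following data.

1. Finitely many connected hyperbolic surfaces $Y_j$ of finite area, with special points of angles $2\pi b_h\ge0$.
2. Finitely many *collapsed pieces* $Z$. Each is a connected topological surface of genus $g_Z$, with a set $I_Z$ of marked points and $k_Z\ge1$ boundary circles. Discs with fewer than two marked points are excluded.
3. A bijection between the boundary circles and some of the special points. The other special points are marked points $x_i$, of angle $2\pi a_i$. The glued surface is connected of genus $g$, and each mark occurs once.

For each collapsed piece we impose the Gauss–Bonnet condition

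$$\sum_{h\in\partial Z}b_h=\sum_{i\in I_Z}a_i-\big(2g_Z-2+|I_Z|+k_Z\big).\tag{4.1}$$

Isomorphisms are orientation-preserving isometries of the $Y_j$ respecting these data. An unmarked annulus is an ordinary node, and (4.1) forces a cusp on both sides of it.

**Theorem 2.** *The set $\overline{\mathcal M}(a)$ of isomorphism classes of $a$-stable cone surfaces carries a compact metrizable topology in which the coarse space of $\mathcal M$ is open and dense. If smooth surfaces converge to a point of $\overline{\mathcal M}(a)$, then along a subsequence their metrics converge smoothly to those of the $Y_j$ away from the special points, and all the area goes to the $Y_j$. If all $a_i<1$, the space is Hassett's, with weights $1-a_i$.*

**Construction.** Consider pairs $(\Sigma,\nu)$ of a stable curve and a measure on it of mass $2\pi\chi(a)$. In each chart of $\overline{\mathcal M}$ give them the weak topology of measures on the universal curve, and divide by automorphisms. This yields a compact metrizable space. Let $\widehat{\mathcal M}$ be the closure in it of the smooth curves with their hyperbolic area measures.

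By Theorem 1, at each point of $\widehat{\mathcal M}$ the measure is the hyperbolic area on the components with $\chi_v>0$, and vanishes elsewhere. It determines their metrics. Take these components as the $Y_j$. Take as collapsed pieces the connected components of the rest, with the nodes opened. Summing $\chi_v=0$ over a piece gives (4.1). For a node between hyperbolic components (4.1) follows from $b_h,b_{h'}\ge0$. We obtain a map $\Phi:\widehat{\mathcal M}\to\overline{\mathcal M}(a)$, and we give the target the quotient topology.

**Every stable cone surface occurs.** Replace each unmarked annulus by a node, and each other piece by a smooth pointed curve of the same type. This gives a stable curve. Let $T\to\infty$ and put $p=0$ on the $Y_j$.

For a piece on which the sum (4.1) vanishes, take $b_h=0$, $p_Z=0$ and $\ell_e=T$. For any other piece choose positive numbers $b_h^T\to b_h$ with the same sum, and take $p_Z=-T$ and $\ell_e=T/b_h^T$.

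For large $T$ the $Y_j$ still have positive area and (3.2) holds. So the chosen flow is $b(\ell)$, and Theorem 1 produces the required limit. Hence $\Phi$ is onto and $\mathcal M$ is dense.

**Separation.** It suffices to show that the equivalence relation defined by $\Phi$ is closed. Let $(\Sigma_k,\nu_k)$ and $(\Sigma_k',\nu'_k)$ be convergent sequences with the same images. Pass to a subsequence with constant combinatorial data. We may also assume that the common hyperbolic components converge, with their measures, in their own Deligne–Mumford spaces, and that the remaining components converge.

The gluing maps are continuous. So both limits are obtained from the same measured stable curves by attaching curves of zero mass, of the same topological types and at the same points. They therefore have the same image under $\Phi$.

The quotient of a compact metrizable space by a closed relation is compact and metrizable. Nodal curves always give a collapsed piece, so $\mathcal M$ is open and embedded. The convergence statement follows from the compactness of $\widehat{\mathcal M}$ and Theorem 1.

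**Small angles.** If all $a_i<1$, the right side of (4.1) is nonnegative only for an unmarked annulus, or for a disc with $\sum_{I_Z}(1-a_i)\le1$. These are the nodes and the permitted collisions of [5], and positivity of the areas is Hassett's stability condition. Thus $\Phi$ has the same fibres as the continuous map from $\widehat{\mathcal M}$ to Hassett's space given by reduction. The two quotients are homeomorphic, in agreement with [6]. $\square$

### 4.2 There Is No Algebraic Model

**Theorem 3.** *Let $g\ge1$ and suppose that some $a_i>1$. Let $Y$ be any projective compactification of the coarse space of $\mathcal M$.*

*(i) The identity does not extend to a continuous map $Y\to\overline{\mathcal M}(a)$.*

*(ii) There is a point of $Y$ near which $\kappa(a)$ has no bounded potential.*

Work in the chart $U$ of example (3.9). Resolving the map to $Y$, we get a smooth proper modification $Y'\to U$ with normal crossing boundary, which maps holomorphically to $Y$.

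Near a point of $Y'$ over the origin, each $t_e$ is a unit times a monomial in the local equations $y_j$ of the boundary. With $r_j=\log|y_j|^{-2}$ this reads

$$\ell=\sum_jr_j\,\mathbf m_j+O(1),\qquad\mathbf m_j\in\mathbb Z_{\ge0}^2 .$$

Finitely many such neighbourhoods cover the fibre over the origin. Following the paths $\ell=T\ell^0$, we see that the corresponding cones spanned by the $\mathbf m_j$ cover the positive quadrant. Hence one cone is two-dimensional. Let $y$ be the centre of its neighbourhood.

The paths $r=Tr^0$, with $r^0_j>0$, all tend to $y$. By (3.9) they give infinitely many different pairs of limiting angles. This proves (i).

Suppose now that $\kappa(a)=dd^c\phi$ near $y$ with $\phi$ bounded, and write $\hat\kappa=dd^c\hat\phi$ with $\hat\phi$ smooth. By (2.4), $S+\phi-\hat\phi$ is pluriharmonic off the boundary. Its average over the arguments of the $y_j$ is therefore affine in $r$. By Theorem 1(i) this average is $-E(\sum r_j\mathbf m_j)+O(1)$. Since $E$ is homogeneous, it must be linear on a two-dimensional cone. This contradicts (3.9) and proves (ii). $\square$

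## 5 Zero Area And Intersection Numbers

In this section we let the area tend to zero in the signed volume

$$\mathcal V(a)=\frac1{N!}\int_{\mathcal M}\Big(\frac{\kappa(a)}2\Big)^N .$$

By (2.7) this is the normalization of [8]. The limit of the integrand is easy to find. The difficulty is to exclude a loss of mass at the boundary, and this is where Theorem 1 enters.

### 5.1 Veech's Volume

Let $a^0$ have positive non-integral entries and $\chi(a^0)=0$. Each curve then carries a flat metric with these angles, unique up to scale. We recall the following results of Veech [10].

The rotational holonomy is a submersion $\mathrm{hol}$ from Teichmüller space to a torsor under $H^1(\Sigma,\mathbb R/\mathbb Z)$. Its fibres, the *leaves*, are complex manifolds of dimension $N-g=2g-3+n$. Along a leaf the metrics are $|\zeta|^2$, with $\zeta$ a holomorphic family of multivalued differentials. The periods of $\zeta$ are local projective coordinates on the leaf, and the area is a nondegenerate Hermitian form in them.

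Hence $\alpha=-dd^c\log\mathrm{Area}(\zeta)$ is nondegenerate on the leaves. Let $\varpi$ be the cup product form on the torus, and set

$$\mathcal V^{flat}(a^0)=(-1)^g\int_{\mathcal M}\frac{\mathrm{hol}^*\varpi^g}{g!}\wedge\frac{\alpha^{N-g}}{(N-g)!}.\tag{5.1}$$

Up to normalization the integrand is Veech's volume form. It vanishes nowhere.

**Theorem 4.** *For every such $a^0$ and every $\lambda\in\mathbb R^n$ with $\sum\lambda_i=1$,*

$$\lim_{\chi\downarrow0}\frac{\mathcal V(a^0-\chi\lambda)}{\chi^{2g-3+n}}=\mathcal V^{flat}(a^0)\ne0 .\tag{5.2}$$

*The rescaled volume forms converge in $L^1(\mathcal M)$.*

### 5.2 The Pointwise Limit

Put $a=a^0-\chi\lambda$ and $F_\chi=\kappa(a)$. Minimizing (2.1) over additive constants shows that, up to a function of $\chi$ alone, $S$ equals

$$\tilde S_\chi=\min_w\Big[Q_a(w)+2\chi\log\int e^wdA_a\Big].$$

The minimizer solves $dd^cw+\hat\Theta_a=\chi\,e^wdA_a/\int e^wdA_a$. By the implicit function theorem in $W^{2,q}$ modulo constants, it is smooth in the moduli and in $\chi$ up to $\chi=0$. So are $\tilde S_\chi$ and $F_\chi$. A dot will denote the derivative at $\chi=0$.

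As $\chi\to0$, only the variations of $\rho$ survive in (2.7). Thus

$$F_0=-2\,\mathrm{hol}^*\varpi,\qquad F_0^{\,g+1}=0 .$$

Over a leaf, the flat metric of unit area has $\varphi=\log|\zeta|^2-\log\mathrm{Area}(\zeta)$, so that $\Theta_0=\pi^*\alpha$. Since $\Theta_\chi$ has fibre integral $\chi$, we get $\dot F=2\pi_*(\Theta_0\wedge\dot\Theta)=2\alpha$ on the leaf. It follows that, pointwise,

$$\chi^{g-N}F_\chi^N\longrightarrow\binom Ng F_0^{\,g}\wedge\dot F^{N-g}.\tag{5.3}$$

After division by $2^NN!$ the right side is the integrand of (5.1).

### 5.3 The Action To First Order In The Area

Work in a plumbing chart and put $|\ell|=1+\sum_e\ell_e$. We claim that

$$\big|\tilde S_\chi-\tilde S_0-\chi\dot{\tilde S}\big|\le C\chi^2|\ell|+C_\chi ,\tag{5.4}$$

where $C$ does not depend on $\chi$.

For a function $d$ of total sum zero on the vertices, let $\mathcal E(d)$ be the least value of $\sum\ell_eb_e^2$ among flows on the edges with net outflow $d$. This is a quadratic form. Using a spanning tree we get $\mathcal E(d)\le|\ell|\,\|d\|_1^2$.

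Let $d^0$ and $p^0$ be the outflow and the multipliers at $\chi=0$, and put $\lambda_v=\sum_{i\in v}\lambda_i$. By (3.1), $E_\chi$ is the minimum of $\mathcal E(d^0+\chi(\lambda-y))$ over probability vectors $y$. Expanding by means of (3.2),

$$E_\chi=E_0-2\chi\big(\max p^0-\lambda\cdot p^0\big)+O(\chi^2|\ell|).\tag{5.5}$$

On the other hand, if $w_0$ is the flat minimizer,

$$\dot{\tilde S}=2\log\int e^{w_0}dA_{a^0}-2\sum_i\lambda_i\int w_0\,\sigma_i .$$

By (3.5), $w_0-p^0$ has bounded Dirichlet integral. Interior estimates bound its oscillation on each core. By Cauchy–Schwarz along the necks, its means on different cores differ by $O(|\ell|^{1/2})$. Adding a constant, we have $w_0=p^0_v+O(|\ell|^{1/2})$ on every $K_v$.

On the necks and ends $w_0$ is harmonic, so it is bounded by its values on the cores. Also $\int dA_{a^0}=O(|\ell|)$. Therefore

$$\dot{\tilde S}=2\big(\max p^0-\lambda\cdot p^0\big)+O(|\ell|^{1/2}).\tag{5.6}$$

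Theorem 1(i) gives $\tilde S_\chi=-E_\chi+O_\chi(1)$, also for $\chi=0$. Together with (5.5) and (5.6) this proves (5.4).

We now glue the local actions. Two rounded reference metrics differ by a function smooth on the universal curve, and their curvatures vanish near the nodes. By (2.3) the actions of two charts therefore differ by a function smooth across the boundary and quadratic in $a$. A partition of unity gives a global function, still denoted $\tilde S_\chi$, with

$$F_\chi=\vartheta_\chi-dd^c\tilde S_\chi .\tag{5.7}$$

Here $\vartheta_\chi$ is closed, smooth on $\overline{\mathcal M}$ and quadratic in $\chi$. The function $\tilde S_\chi$ is bounded above and satisfies (5.4).

### 5.4 A Comparison Inequality

Replace $\mathcal M$ by a finite unramified cover having a smooth projective compactification with simple normal crossing boundary, over which the stable curve extends [19]. This multiplies all integrals by the degree.

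Let $\Omega$ be a Kähler form on the compactification. Let $L\ge1$ be minus the logarithm of the squared norm of a section cutting out the boundary. Then $L$ is comparable to $|\ell|$, and $dd^cL$ extends smoothly.

For real $(1,1)$-forms on $\mathcal M$ write $T\preceq T'$ if $T\le T'-dd^c\psi$ for some smooth $\psi$ bounded below. This relation is transitive and additive. The next lemma is an elementary case of the monotonicity of Monge–Ampère masses [20].

**Lemma.** *Let $R$ be a smooth closed positive $(N-1,N-1)$-form on $\mathcal M$ with $\int\Omega\wedge R<\infty$. If $T\preceq T'$, $T\wedge R\ge0$ and $T'\wedge R$ is integrable, then $\int T\wedge R\le\int T'\wedge R$.*

Indeed, for $\epsilon>0$ the function $\psi+\epsilon L$ is an exhaustion. On a regular sublevel set $G$, Stokes' theorem and the positivity of $R$ give $\int_Gdd^c(\psi+\epsilon L)\wedge R\ge0$. Hence

$$\int_GT\wedge R\le\int_G(T'+\epsilon\,dd^cL)\wedge R .$$

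Let $G$ increase to $\mathcal M$, and then let $\epsilon\to0$. $\square$

By induction on the number of factors, any product of closed positive $(1,1)$-forms which are $\preceq C\Omega$ has finite mass.

### 5.5 No Mass Is Lost

Let $\omega_P$ be the Carlson–Griffiths Kähler form of Poincaré growth [21]. Its potential is minus a sum of $\log\log$ terms, so $\omega_P\preceq C\Omega$. The Teichmüller metric is the Kobayashi metric [22], so the Schwarz lemma on punctured polydiscs bounds it by a multiple of $\omega_P$. By (2.6) there is a constant $B$ with $F_\chi\le\frac12B\chi\,\omega_P$. Set

$$T_\chi=B\chi\,\omega_P-F_\chi\ge0 .$$

Then $-T_\chi\le F_\chi\le T_\chi$, and so

$$|F_\chi^N|\le T_\chi^N .\tag{5.8}$$

Moreover $T_0^{\,g+1}=0$, and $T_\chi\preceq C\Omega$ by (5.7).

Put $D_\chi=(T_\chi-T_0)/\chi$. Eqs.(5.4) and (5.7) give

$$D_\chi\preceq\dot T+C\chi\,\Omega,\qquad\dot T\preceq D_\chi+C\chi\,\Omega .\tag{5.9}$$

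Fix a small $\chi_0>0$ and let $P=T_{\chi_0}/\chi_0+2C\chi_0\Omega$, a closed positive form. For $\chi\le\chi_0$, (5.9) implies

$$D_\chi\preceq D_{\chi_0}+2C\chi_0\Omega\le P .$$

Hence $T_\chi\preceq T_0+\chi P$. Applying the Lemma to one factor at a time,

$$\int T_\chi^N\le\int(T_0+\chi P)^N=\binom Ng\chi^{N-g}\int T_0^{\,g}\wedge P^{N-g}+O_{\chi_0}(\chi^{N-g+1}).\tag{5.10}$$

The form $\dot T$ need not be positive. However, $T_0^{\,g}\wedge\dot T^j$ is positive, being the limit of $T_0^{\,g}\wedge(T_\chi/\chi)^j$. Since $\dot T\preceq P\preceq C'\Omega$, the Lemma shows inductively that its products with powers of $P$ and $\Omega$ have finite mass.

After multiplication by $T_0^{\,g}$ we may replace $P$ by $D_{\chi_0}+2C\chi_0\Omega$. By (5.9) this form is $\preceq\dot T+3C\chi_0\Omega$. The Lemma, again applied factor by factor, gives

$$\int T_0^{\,g}\wedge P^{N-g}\le\int T_0^{\,g}\wedge(\dot T+3C\chi_0\Omega)^{N-g}.$$

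Letting first $\chi\to0$ in (5.10), and then $\chi_0\to0$, we obtain

$$\limsup_{\chi\to0}\ \chi^{g-N}\int T_\chi^N\le\binom Ng\int T_0^{\,g}\wedge\dot T^{N-g}<\infty .$$

The nonnegative densities $\chi^{g-N}T_\chi^N$ converge pointwise to the density on the right. By the lemmas of Fatou and Scheffé they converge in $L^1$. By (5.8) they dominate the densities in (5.3), which therefore also converge in $L^1$. This proves Theorem 4. $\square$

As a check of the normalization take $g=0$, $n=4$ and $a_i=\frac12-\frac\chi4$. Then $\mathcal V=\frac12(1-\sum a_i^2)\sim\chi/2$. On the flat side $\alpha$ is $1/4\pi$ times the Poincaré area form of the thrice-punctured sphere, whose area is $2\pi$. Both sides of (5.2) equal $1/2$.

### 5.6 Flat Volumes As Intersection Numbers

We now use one result of [8, Theorem 2.1]. On each chamber cut out by the hyperplanes $\sum_{i\in I}a_i\in\mathbb Z$, the volume $\mathcal V$ is a polynomial with rational coefficients, given by a finite sum over stable graphs of tautological intersection numbers.

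**Corollary.** *Let $\mathcal C$ be a chamber with a facet on $\chi=0$. Its polynomial is divisible by $\chi^{2g-3+n}$. The quotient equals $\mathcal V^{flat}$ at every point of the closed facet with positive non-integral entries. In particular $\mathcal V^{flat}$ is continuous and piecewise polynomial wherever it is defined.*

Divisibility follows from (5.2) at interior points of the facet. At any other point, choose $\lambda$ so that the ray in (5.2) enters $\mathcal C$. The limit does not depend on $\lambda$, so it is the value of the quotient. $\square$

Thus Veech's volume is given by intersection numbers at all non-integral weights, with no exceptional set of measure zero. Theorem 4 also shows that the local decay exponent $2g-3+n$ of [8, Theorem 1.4] is optimal in every genus.

Two limitations should be noted. We have assumed that the original marked points are cone points, although cusps do arise in the limits. Also, Theorem 2 is topological: (3.8) describes the Weil–Petersson form along the boundary strata, but we have not constructed a symplectic structure transverse to them.
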